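\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\EE}{\mathbf E}
\newcommand{\Eb}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}

\title{Sums of $S$-units with values of $E$-functions\protect\\
as coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

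\begin{abstract}
We consider sums of $S$-units whose coefficients are values of Siegel
$E$-functions at algebraic points, or are algebraic over such values.
If no subsum vanishes, the sum is at least a constant times
$H^{-\varepsilon}$ times its largest term, where $H$ is the height of
the $S$-units. This extends the inequality of Evertse and of van der
Poorten and Schlickewei from algebraic coefficients to an algebraically
closed field of infinite transcendence degree. The geometric step is a
propagation theorem: a polynomial of small normalized height that has
large index at one point of a linear flow has positive index along the
leaf through that point. It allows a Pad\'e construction to be combined
with Roth's method, however far apart the heights of the approximations
are. We deduce results on prime factors of rational approximations and
on the growth of recurrence sequences.
\end{abstract}

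\section{Introduction}\label{sec:introduction}
Restricting the prime factors of a rational number limits how well it
can approximate an algebraic number. Ridout's theorem of 1957
\cite{ridout} lowers Roth's exponent $2+\varepsilon$ to $\varepsilon$
when numerator and denominator are composed of fixed primes. In the
1980s, Evertse \cite{evertse} and van der Poorten and Schlickewei
\cite{vdps} derived a version with any number of terms from the
$p$-adic Subspace Theorem. It says that a nondegenerate sum of
$S$-units with algebraic coefficients is almost as large as its largest
term.

The quantitative theory of $E$-functions began with Siegel in 1929 and
was developed by Shidlovskii \cite{shidlovskii}. Fischler and Rivoal
\cite{fr1} obtained a polynomial lower bound for every nonzero linear
form in values of $E$-functions. They recorded the conjecture that
Roth's theorem holds for these values, and proved it for $E$-functions
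with rational coefficients at rational points \cite{fr2}. Adamczewski
and Faverjon \cite{af} have recently given general algebraic
independence measures.

These measures lose a fixed power of the height and take no account of
prime factors. Baker's theory \cite{baker} does exploit prime factors
when one $S$-unit approximates $\beta e^\alpha$, with $\alpha,\beta$
algebraic. To our knowledge, however, no bound of the form
$H^{-\varepsilon}$ was available for
\[
 |e+1-2^a3^b|,\qquad |J_0(1)-2^a3^b|,\qquad |2^ae-3^b-5^c|
 \qquad(a,b,c\in\Z).
\]

We prove such a bound for all values of $E$-functions and any number of
terms. Regard $\Qb$ as a subfield of $\C$. An $E$-function is a series
$\sum_jb_jz^j/j!\in\Qb[[z]]$ satisfying a linear differential equation
over $\Qb(z)$, for which the conjugates of $b_j$ and a common
denominator of $b_0,\ldots,b_j$ grow at most exponentially. The values
of $E$-functions at algebraic points form a ring $\EE$, and the point
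can always be taken to be $1$. Let $\Eb$ be the algebraic closure in
$\C$ of the fraction field of $\EE$. Write $H(a)=e^{h(a)}$ for the
absolute affine Weil height of a tuple $a$ of algebraic numbers.

\begin{theorem}[The $S$-unit inequality over $\Eb$]\label{thm:main}
Let $K\subset\C$ be a number field, let $\Gamma\subset K^*$ be a
finitely generated group, and let $\xi_1,\ldots,\xi_n\in\Eb$. For every
$\varepsilon>0$ there is $C>0$ such that
\[
 \left|\sum_{k=1}^na_k\xi_ku_k\right|
 \geq(2H(a))^{-C}H(u)^{-\varepsilon}\max_k|u_k|
\]
for all $a\in K^n$ and $u\in\Gamma^n$ for which no nonempty subsum of
$\sum_ka_k\xi_ku_k$ vanishes.
\end{theorem}

One cannot take $\varepsilon=0$, since the numbers $2^a3^b$ are dense
in the positive reals. The constant $C$ depends on all the fixed data
and is ineffective. The theorem is the $S$-unit case of the expected
Subspace Theorem for $\EE$. We do not prove the conjecture of Roth type
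for unrestricted rational approximations.

The proof uses $m$ exceptional sums, each with its own Pad\'e variable
$z_i$. As in the graded Pad\'e approximations of Chudnovsky
\cite{chudnovsky} and of \cite{fr2}, we adjoin variables that follow
the dual differential system. The nonvanishing argument uses the chain
of components of Philippon \cite{philippon} and Faltings
\cite{faltings}. Three further devices come from the separated-weight
arguments for $\pi$ \cite{openai} and for logarithms \cite{ljz}: a
length bound for a commuting frame, the comparison of normal bases, and
the absorption of a Taylor tail by the weight filtration. We add a
height estimate to the length bound. This estimate forces the relevant
component to be invariant under the flow.

\paragraph{Proof outline.}
We construct a polynomial of small height that vanishes too much at a
tuple of $S$-units.
\begin{enumerate}
\item \textit{Reduce to a generic sequence.}
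A failure of the theorem gives $S$-unit points $v$ very close to a
hypersurface with coefficients in $\EE$. They lie on no hypersurface of
bounded degree and small height.
\item \textit{Construct the auxiliary polynomial.}
After the substitution $z=(\nu!)^{1/\nu}\zeta$, the Taylor polynomial
of order $\nu$ of an $E$-function has height $O(\nu)=o(\log\nu!)$.
Siegel's lemma gives a polynomial of negligible height in these
coordinates.
\item \textit{Show that it has large index.}
The exponents of the $S$-units are balanced, so their arithmetic cost
has order $\sqrt m$. The analytic gain has order $m$.
\item \textit{Propagate the vanishing and conclude.}
Theorem~\ref{thm:propagation} removes the Pad\'e and dual variables.
The product theorem then gives a hypersurface excluded in the first
step.
\end{enumerate}

\paragraph{Organization.}
Part~\ref{part:propagation} defines the index along a flow and proves
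the propagation theorem. Part~\ref{part:proof} carries out the four
steps above. Part~\ref{part:consequences} contains applications and a
discussion of the limits of the method. Appendix~\ref{app:product}
proves the form of the product theorem that we use.

\part{The propagation theorem}\label{part:propagation}
\section{Vanishing along a linear flow}\label{sec:flow}
\paragraph{Notation.}
For a place $\fq$ of a number field $L$, let $|\cdot|_\fq$ extend the
standard absolute value of $\Q$, and put
$d_\fq=[L_\fq:\Q_\fq]/[L:\Q]$. Thus
$h(a)=\sum_\fq d_\fq\log\max(1,|a_1|_\fq,|a_2|_\fq,\ldots)$. The height
of a polynomial, or of a finite family of polynomials, is the height of
the tuple of all coefficients.

Fix $E$-functions $f_1,\ldots,f_n$. By Andr\'e's theorem
\cite[Th\'eor\`emes 4.2 and 4.3]{andre}, each is annihilated by an
operator whose only singularities are $0$ and $\infty$, and which has a
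basis of solutions $(E_1,\ldots,E_l)z^\Theta$. Here the $E_j$ are
$E$-functions and $\Theta$ is an upper triangular rational matrix. Take
the direct sum of the companion systems for $z\,d/dz$. We obtain a
column $F$ of $s$ $E$-functions and a fundamental matrix $\cU$ with
\[
 zF'=MF,\qquad z\,\cU'=M\cU,\qquad \cU(z)=\mathcal E(z)z^\Theta,
\]
where $M$ has entries in $\Qb[z,z^{-1}]$ and $\mathcal E$ is a matrix
of $E$-functions. After a rational change of basis,
$y^0F=(f_1,\ldots,f_n)^{\mathsf T}$ for an integer $n\times s$ matrix
$y^0$ with no zero entry. Set
\[
 \Phi(z,t)=\cU(z)\,\cU(z(1+t))^{-1}=\sum_{k\geq0}\Phi_k(z)t^k,
 \qquad y(z)=y^0\Phi(1,z-1).
\]
The matrix $y(z)$ is holomorphic for $|z-1|<1$, and
\begin{equation}\label{eq:constant}
 y(z)F(z)=(f_1(1),\ldots,f_n(1))^{\mathsf T}.
\end{equation}
Let $\Phi_{\leq\nu}$ and $F_{\leq\nu}$ be the Taylor polynomials of
order $\nu$ at $t=0$ and $z=0$, respectively.

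Fix $m,r\geq1$ and integers $\nu_i\geq2$, $D_i\geq1$ for
$1\leq i\leq m$. Put
\[
 w_i=\log\nu_i!,\qquad \rho_i=(\nu_i!)^{1/\nu_i},\qquad N_i=\nu_iD_i,
 \qquad\text{so that}\quad N_ih(\rho_i)=D_iw_i.
\]
The $i$th block of variables is
$(z_i,y_i,X_i)\in\C^*\times\C^{n\times s}\times\C^r$. There are
$J=m(1+ns+r)$ variables in all. For a polynomial $P$, let $h^*(P)$ be
its height after the substitutions $z_i=\rho_i\zeta_i$. At a point
$x=(z_i,y_i,X_i)_i$, expand
\begin{equation}\label{eq:expansion}
 P\Bigl(\bigl(z_i(1+t_i),\ y_i\Phi(z_i,t_i)+\eta_i,\
 X_i+\chi_i\bigr)_i\Bigr)
\end{equation}
in powers of $(t,\eta,\chi)$. An exponent
$\gamma=(\gamma^t,\gamma^\eta,\gamma^\chi)$ has weight
\[
 \wt\gamma=\sum_{i=1}^m\left(\frac{\gamma^t_i}{N_i}
 +\frac{|\gamma^\eta_i|+|\gamma^\chi_i|}{D_i}\right).
\]
The \emph{index} $\iota(P,x)$ is the least weight of a nonzero term.

\begin{theorem}[Propagation along the leaf]\label{thm:propagation}
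There is a constant $C_*$, depending only on the system and on $m,r$,
with the following property. Suppose that each term of
$N_1,D_1,N_2,D_2,\ldots,N_m,D_m$ exceeds $C_*$ times the next. Let
$P\ne0$ have algebraic coefficients, degree at most $N_i$ in $z_i$, and
degree at most $D_i$ in each other variable of block $i$. Let
$v_i\in(\Qb^*)^r$ and $x_0=(1,y^0,v_i)_i$. If
\[
 \iota(P,x_0)\geq1,\qquad C_*\bigl(h^*(P)+N_1\bigr)<\min_iD_iw_i,
\]
then $P$ has index at least $1/(J+1)$ at $(z_i,y(z_i),v_i)_i$ for all
$z_1,\ldots,z_m$ near $1$.
\end{theorem}
The proof occupies the rest of this section.

\subsection{The truncated flow}
\begin{lemma}[Normalized heights]\label{lem:heights}
There is a constant $\kappa$ such that the entries of $\Phi_k$ are
Laurent polynomials with exponents in $[-\kappa k,\kappa k]$. For
$\nu\geq2$ and $\rho=(\nu!)^{1/\nu}$, both $F_{\leq\nu}(\rho\zeta)$ and
$\Phi_{\leq\nu}(\rho\zeta,t)$ have height $O(\nu)$.
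\end{lemma}
\begin{proof}
The first assertion follows by induction from
$(1+t)\partial_t\Phi=-\Phi\,M(z(1+t))$.

For fixed $B\geq1$, the tuple $(\rho^j/j!)_{j\leq B\nu}$ has height
$O(\nu)$. Indeed, its archimedean absolute values are at most
$e^\rho\leq e^\nu$. Only primes $p\leq B\nu$ occur in its denominators,
and Legendre's formula gives
\[
 \ord_p(j!)-\frac j\nu\ord_p(\nu!)
 \leq B\left(1+\frac{\log\nu}{\log p}\right).
\]
Multiply by $\log p$ and sum, using Chebyshev's bounds. This proves the
claim, and with it the assertion about $F$.

The $E$-function $\det\mathcal E$ has exponential type and no zero in
$\C^*$. It therefore equals $cz^ae^{\beta z}$, and its first two Taylor
coefficients of order at least $a$ show that $c,\beta\in\Qb$. Hence
$\mathcal E^{-1}=z^{-a}\mathcal G$ for a matrix $\mathcal G$ of
$E$-functions, and
\[
 \Phi(z,t)=z^{-a}\mathcal E(z)\,(1+t)^{-\Theta-a}\,\mathcal G(z(1+t)).
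\]
The entries of the middle factor are rational combinations of functions
$(1+t)^\alpha\log^l(1+t)$ with $\alpha\in\Q$. Their first $\nu+1$
Taylor coefficients have height $O(\nu)$. It follows that the
coefficient of $z^{j-a}t^k$ in $\Phi$ is $\phi_{jk}/j!$, where the
family $(\phi_{jk})_{j\leq B\nu,\,k\leq\nu}$ has height $O(\nu)$. The
preceding paragraph and $h(\rho)\leq\log\nu$ complete the proof.
\end{proof}

Let $P_\gamma(x)$ be the coefficient of $(t,\eta,\chi)^\gamma$ in
\eqref{eq:expansion} when $\Phi$ is replaced by $\Phi_{\leq\nu_i}$ in
block $i$. The omitted terms have weight greater than that of $\eta_i$.
Thus \emph{this replacement changes neither the index nor the
coefficients of least weight}. Suppose that $P$ satisfies the degree
bounds of Theorem~\ref{thm:propagation} and that $N_1=\max_iN_i$. By
Lemma~\ref{lem:heights}, the $P_\gamma$ are Laurent polynomials with
exponents $O(N_i)$ in $z_i$ and $O(D_i)$ in the other variables of
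block $i$, and
\begin{equation}\label{eq:derivative-height}
 h^*\bigl((P_\gamma)_\gamma\bigr)\leq h^*(P)+O(N_1).
\end{equation}

Locally we also use the \emph{flat coordinates}
$\omega=(\log z_i,\ y_i\cU(z_i),\ X_i)_i$, with weight $1/N_i$ for
$\log z_i$ and $1/D_i$ for the rest of block $i$. Their increments in
\eqref{eq:expansion} are $\log(1+t_i)$, $\eta_i\cU(z_i(1+t_i))$, and
$\chi_i$. Hence the index is the weighted order of vanishing in
$\omega$. For the same reason, $P_\gamma$ is a combination, with
holomorphic coefficients, of $\omega$-derivatives of $P$ of weight at
most $\wt\gamma$. Therefore
\begin{equation}\label{eq:index-loss}
 \iota(P_\gamma,x)\geq\iota(P,x)-\wt\gamma.
\end{equation}
The coordinate field of $\log z_i$ is the algebraic vector field
$\nabla_i=z_i\partial_{z_i}-(y_iM(z_i))\cdot\partial_{y_i}$.
Multiplying $\cU$ on the right by a constant matrix in each block, we
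can arrange that the other flat coordinate fields agree with
$\partial_{y_i},\partial_{X_i}$ at any one given point. This does not
change weighted orders.

\subsection{Multiplicities and heights on a component}
We use Bernstein's bound and its arithmetic form, due to Mart\'inez and
Sombra \cite[Theorem 1.1 and the bound following it]{ms}. Let
$g_1,\ldots,g_k\in\Qb[x_1,\ldots,x_k]$ have degree at most $e_a$ in
$x_a$, and let $T_j$ be the number of terms of $g_j$. Their isolated
common zeros $x$ in $(\Qb^*)^k$, with local lengths $\mu_x$, satisfy
\begin{equation}\label{eq:bezout}
 \sum_x\mu_x\leq k!\prod_be_b,\qquad
 \sum_x\mu_xh(x_a)\leq(k-1)!\prod_{b\ne a}e_b
 \sum_{j=1}^k\bigl(h(g_j)+\log T_j\bigr).
\end{equation}

A \emph{normal basis} at a smooth point $x$ of a variety $Z$ is a set
of vectors giving a basis modulo $T_xZ$. The length estimate in the
next proof is that of \cite[Lemma 3]{ljz}.

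\begin{lemma}[Small points on a component of high multiplicity]
\label{lem:component}
Let $d_1,\ldots,d_J$ be positive integers, and write
$d_\cA=\prod_{a\in\cA}d_a$. Let $\mathfrak F$ be a finite family in
$\Qb[x_1,\ldots,x_J]$, of degree at most $Bd_a$ in $x_a$, with $T$ terms
in all. Put $\mathfrak h=h(\mathfrak F)+\log T$. Let $Z$ be a component
of its zero set, of codimension $k\geq1$, and let $\cA,\cB$ be sets of
$k$ indices. Let $\Sigma$ be a nonempty finite set of smooth points of
$Z$ in $(\Qb^*)^J$, lying on no other component. Assume the following.
\begin{enumerate}
\item For each $a\notin\cA$, the coordinate $x_a$ is the same root of
unity at all points of $\Sigma$.
\item Near each point of $\Sigma$ there are analytic coordinates
$\omega_b$, of weights $1/d_b$, in which every $f\in\mathfrak F$ has
order at least $\sigma>0$ at every point of $Z$.
\item Both $(\partial/\partial x_a)_{a\in\cA}$ and
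$(\partial/\partial\omega_b)_{b\in\cB}$ are normal bases at each point
of $\Sigma$.
\end{enumerate}
Then, with $C$ depending only on $J,B,\sigma$,
\begin{equation}\label{eq:component}
 |\Sigma|\,d_\cB\leq Cd_\cA,\qquad
 d_ah(x_a)\,d_\cB\leq C\mathfrak h\,d_\cA
 \quad(x\in\Sigma,\ 1\leq a\leq J).
\end{equation}
\end{lemma}
\begin{proof}
Let $V$ be the slice through $\Sigma$ obtained by fixing the
coordinates outside $\cA$. Choose $k$ linear combinations $g_j$ of the
$f|_V$ for which all points of $\Sigma$ are isolated zeros. At each of
the $k$ steps, the coefficient vector must avoid finitely many proper
linear subspaces. We may therefore take its entries to be roots of
unity. Then $h(g_j)+\log T_j\leq2\mathfrak h$.

Near $x\in\Sigma$, write a point in the coordinates $\omega$ as
$p+\tau$, where $p\in Z$ and $\tau$ is supported on $\cB$. By the second
assumption, the expansion of $f$ in $\tau$ has no term $\tau^\beta$
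with $\sum_b\beta_b/d_b<\sigma$. Since $V$ is transverse to $Z$, the
$\tau_b$ are local coordinates on $V$. The $g_j$ thus lie in the
monomial ideal of weight at least $\sigma$. Its colength is at least
the volume $\sigma^kd_\cB/k!$ of the corresponding simplex. Insert this
lower bound for $\mu_x$ in \eqref{eq:bezout}.
\end{proof}

We will use the following observation. A set $\cA$ is a coordinate
normal basis at a general point of $Z$ exactly when the remaining
coordinates form a transcendence basis of $\Qb(Z)$. Tuples of roots of
unity are Zariski dense. Hence the points satisfying the first
assumption are dense in $Z$, and $\Sigma$ can be chosen to be a whole
general fibre of the projection to these coordinates.

\subsection{Invariance of the component}
We prove Theorem~\ref{thm:propagation}. Put $\sigma=1/(J+1)$. For
$1\leq j\leq J+1$, the set $Z_j=\{x:\iota(P,x)\geq j\sigma\}$ is the
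zero set of the $P_\gamma$ with $\wt\gamma<j\sigma$. It is a proper
closed set containing $x_0$. Choose a component of $Z_{J+1}$ through
$x_0$, a component of $Z_J$ containing it, and so on. Only $J$
dimensions are possible, so some component $Z$ of some $Z_j$ is
contained in $Z_{j+1}$ and passes through $x_0$.

Work in the coordinates $\zeta_i=z_i/\rho_i$. Let $\mathfrak F$ consist
of the $P_\gamma$ with $\wt\gamma<j\sigma$, multiplied by a monomial in
$\zeta$ that clears negative exponents. By \eqref{eq:index-loss}, its
members have index at least $\sigma$ on $Z$. By
\eqref{eq:derivative-height}, $\mathfrak h\leq h^*(P)+O(N_1)$. No
coordinate vanishes identically on $Z$, because none vanishes at $x_0$.
Lemma~\ref{lem:component} therefore applies, with $d_a=N_i$ for
$\partial_{\zeta_i}$ and $\nabla_i$, and $d_a=D_i$ for the other
directions of block $i$.

Let $\cB$ be a normal basis at a general point of $Z$, drawn from the
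frame $(\nabla_i,\partial_{y_i},\partial_{X_i})_i$. Expand its exterior
product in coordinate vectors. Each $\nabla_i$ is replaced by a vector
of block $i$, so we obtain a coordinate normal basis $\cA(\cB)$ with
$d_{\cA(\cB)}\leq d_\cB$. The first inequality in \eqref{eq:component}
now gives
\begin{equation}\label{eq:comparable}
 d_\cB\leq Cd_{\cA(\cB')}\leq Cd_{\cB'}
\end{equation}
for any two such frame bases $\cB,\cB'$.

Suppose that some $\nabla_i$ is not tangent to $Z$ at a general point,
and choose $\cB$ containing it. The other frame vectors span
$\ker dz_i$. If $z_i$ were nonconstant on $Z$, they would span the
normal space, and one of them could replace $\nabla_i$ in $\cB$. By
\eqref{eq:comparable}, $N_i$ would then be within a factor $C$ of
another term of $N_1,D_1,\ldots,N_m,D_m$. This is excluded if $C_*>C$.

Thus $z_i$ is constant on $Z$. Since $x_0\in Z$, we have
$\zeta_i=1/\rho_i$ on $Z$. The second inequality in
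\eqref{eq:component}, with $\cA=\cA(\cB)$, yields
\[
 D_iw_i=N_ih(1/\rho_i)\leq C\mathfrak h.
\]
For $C_*$ large this contradicts the height hypothesis. Every
$\nabla_i$ is therefore tangent to $Z$ and preserves its ideal. It
follows that $Z$ contains the integral manifold $(z_i,y(z_i),v_i)_i$
through $x_0$. As $Z\subset Z_1$, the theorem follows.\qed

\part{Proof of the main theorem}\label{part:proof}
\section{Exceptional sums and parameters}\label{sec:parameters}
\subsection{Reduction to a generic sequence}
We use two known Diophantine results.
\begin{enumerate}
\item[(L)] For fixed $K$ and $\xi_1,\ldots,\xi_n\in\EE$, there is $C$
such that every nonzero sum $\sum_ka_k\xi_k$ with $a\in K^n$ has
modulus at least $(2H(a))^{-C}$ \cite[Theorem 1]{fr1}.
\item[(E)] Let $S$ be a finite set of places of $K$ containing the
infinite ones. Only finitely many $x\in\mathbb P^l(K)$ have
$\sum_kx_k=0$, no vanishing proper subsum, and $S$-integral coordinates
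for which $\sum_k\sum_{\fp\in S}d_\fp\log|x_k|_\fp$ is at most half the
logarithmic projective height of $x$ \cite[Theorem 1]{evertse}.
\end{enumerate}
Take $S$ so large that $\Gamma$ consists of $S$-units. Let $\fp_0$ be
the place given by $K\subset\C$.

Suppose that Theorem~\ref{thm:main} fails for some
$\varepsilon\leq1$. For every positive integer $C$ choose a
counterexample $(a,u)$, and put $w=h(u)+C\log(2H(a))$. Along this
sequence $w\to\infty$ and $h(a)=o(w)$. After division by the largest
$u_k$, we have $h(u)=O(w)$, $\max_k|u_k|=1$, and a sum of modulus at
most $e^{-\varepsilon w}$. In what follows we freely pass to
subsequences and multiply $w$ by positive constants.

Assume that each $w^{-1}\log|u_k|$ converges, and discard the terms
with negative limit. The remaining subsum is nonzero by hypothesis and
is still exponentially small in $w$. We may thus suppose that
$\log|u_k|=o(w)$ for all $k$.

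Next take the norm of the linear form $\sum_k\xi_kT_k$ down to the
fraction field of $\EE$, and clear denominators. This gives a form
$\mathcal N\in\EE[T]$ that is divisible over $\C$ by the linear form.
At a point of $K^n$, the two forms vanish together. Hence
$\mathcal N(a_1u_1,\ldots,a_nu_n)$ is nonzero and exponentially small.
Expanding it in monomials and renaming, we may suppose that all
$\xi_k\in\EE$. From now on we use only that the whole sum is nonzero.

Assume that each vector $(w^{-1}\log|u_k|_\fp)_{\fp\in S}$ converges.
The limits generate a free abelian group, of rank $r$ say. Choose fixed
Laurent monomials $v^{(1)},\ldots,v^{(r)}$ in the $u_k$ whose limits
form a basis. An $S$-unit has height $o(w)$ exactly when its limit is
zero. Therefore $a_ku_k=c_kv^{\mu_k}$ with fixed $\mu_k\in\Z^r$, and
\begin{gather}
 h(c)=o(w),\qquad \log|v^{(j)}|=o(w),\qquad
 \lim h(v^\mu)/w>0\quad(0\ne\mu\in\Z^r),\label{eq:sequence}\\
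 0<|\Lambda(v)|\leq e^{-w},\qquad
 \Lambda(X)=\sum_{k=1}^nc_k\xi_kX^{\mu_k}.\label{eq:small}
\end{gather}

Collect the terms of $\Lambda$ with equal exponents. We may assume that
each resulting coefficient is always zero or never zero, and delete
those of the first kind. By (L), the others have modulus $e^{o(w)}$.
At least two remain, by \eqref{eq:small}; in particular $r\geq1$. Make
a monomial change of coordinates and multiply by a monomial, so that
the $\mu_k$ are nonnegative and distinct exponents have distinct first
entries. Let $b\geq1$ be the degree of $\Lambda$ in $X^{(1)}$.

Write $\xi_k=f_k(1)$ and fix the system of Section~\ref{sec:flow}.
Enlarge $K$ to contain the coefficients of $F$ and $M$, extend $S$
accordingly, and put $d=[K:\Q]$. Decreasing $w$ by $o(w)$, we may assume
that $w=\log\nu!$ for an integer $\nu$; then $\nu=o(w)$. Finally set
\[
 \lambda_{j\fp}=\lim w^{-1}\log|v^{(j)}|_\fp,\qquad
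 \lambda_*=\sum_j\sum_{\fp\in S}d_\fp|\lambda_{j\fp}|.
\]
Since $\lambda_{j\fp_0}=0$, the product formula gives
\begin{equation}\label{eq:balance}
 \sum_{\fp\in S\setminus\{\fp_0\}}d_\fp\lambda_{j\fp}=0
 \qquad(1\leq j\leq r).
\end{equation}

\begin{lemma}[Genericity]\label{lem:generic}
For every $B$ there is $\delta>0$ such that, for all sufficiently late
terms of the sequence, $v$ is not a zero of any nonzero $R\in\Qb[X]$
with $\deg R\leq B$ and $h(R)\leq\delta w$.
\end{lemma}
\begin{proof}
Otherwise there are such polynomials with $h(R)=o(w)$ along a
subsequence. All conjugates of $R$ over $K$ vanish at $v$. The reduced
echelon basis of their span is defined over $K$, and has height $o(w)$
by Cramer's rule. After clearing denominators we may therefore assume
that $R$ has coefficients in the integers of $K$.

Take a minimal vanishing subsum of the nonzero terms of $R(v)$. We may
assume that its exponents are fixed. It has at least two terms, so by
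\eqref{eq:sequence} they define a projective point of height at least a
positive constant times $w$. Each term $x_k$ is an $S$-integer with
$\sum_{\fp\in S}d_\fp\log|x_k|_\fp=o(w)$. This contradicts (E).
\end{proof}

\subsection{The truncated hypersurface}
Choose $s_0$ entries $y'$ of $y$ such that $y'(z)$ is a transcendence
basis of $K(z,y(z))$ over $K(z)$. These functions are also
algebraically independent over $\C(z)$, because their Taylor
coefficients at $1$ lie in $K$. For each other entry $y''_l$, let
$R_l\in K[z,y',y''_l]$ be an irreducible polynomial vanishing on the
curve $(z,y(z))$. Let $q(z,y')$ be the product of the leading
coefficients of the $R_l$ in $y''_l$, and let $\mathcal W$ be the common
zero set of the $R_l$.

Neither $q$ nor any $\partial R_l/\partial y''_l$ vanishes identically
on the curve. Fix $0<r_0<1$ such that they have no zero on it above the
circle $|z-1|=r_0$. The implicit function theorem and compactness give
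the following. For $z$ on this circle and all sufficiently small
$\eta'$, there is $(z,y)\in\mathcal W$ with
\begin{equation}\label{eq:lift}
 y'=y'(z)+\eta',\qquad y=y(z)+O(|\eta'|),\qquad 1/q(z,y')=O(1).
\end{equation}

For a term of the sequence, put $\rho=(\nu!)^{1/\nu}$, $z=\rho\zeta$,
and
\[
 G(\zeta,y,X)=\sum_{k=1}^nc_k\bigl(yF_{\leq\nu}(\rho\zeta)\bigr)_k
 X^{\mu_k}.
\]
Let $g$ be its coefficient of $(X^{(1)})^b$. By Lemma~\ref{lem:heights},
$h(G)=o(w)$. For $|z|\leq2$, the tail $F-F_{\leq\nu}$ is at most
$e^{-w+O(\nu)}$. Take a point as in \eqref{eq:lift} with
$|\eta'|\leq e^{-w}$, and take $|X-v|\leq e^{-w}$, in the maximum norm.
Equations \eqref{eq:constant} and \eqref{eq:small} then give
\begin{equation}\label{eq:local-sizes}
 |G|\leq e^{-w+o(w)},\qquad |g|\geq e^{-o(w)},\qquad
 |\zeta|\leq2e^{-w/\nu}.
\end{equation}
The bound for $g$ uses that the leading coefficient of $\Lambda$ in
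$X^{(1)}$ is a single monomial with coefficient of modulus $e^{o(w)}$.

\begin{lemma}[Expansion in powers of $G$]\label{lem:division}
There is a positive integer $C_0$, independent of the term of the
sequence, with the following property. For $D\geq1$ and every monomial
$y'^\beta X^\alpha$ with all exponents at most $D$, we have on
$\mathcal W\times\C^r$
\[
 q^{C_0D}g^Dy'^\beta X^\alpha
 =\sum_{l=0}^DG^lW_{l}^{\beta,\alpha}(\zeta,y,X).
\]
The polynomials $W_l^{\beta,\alpha}$ have degree $O(\nu D)$ in $\zeta$
and $O(D)$ in the other variables. Together they have height $o(w)D$
and involve at most $C_1D^{s_0+r-1}$ monomials in $(y,X)$, where
$C_1\geq1$ is also independent of the term and of $D$.
\end{lemma}
\begin{proof}
Starting from $1$, multiply $\alpha_1$ times by $gX^{(1)}$. At each step
replace $g(X^{(1)})^b$ by $G$ minus its lower terms in $X^{(1)}$. Then
multiply by $g^{D-\alpha_1}$ and by the remaining variables. This gives
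an expansion in powers of $G$ whose coefficients have degree less than
$b$ in $X^{(1)}$ and degree $O(D)$ in $y$ and the other $X^{(j)}$.

Now pseudo-divide these coefficients by each $R_l$ with respect to
$y''_l$. This takes $O(D)$ steps and requires a factor dividing
$q^{C_0D}$. The degrees in all $y''_l$ become bounded. Only $y'$ and
$X^{(2)},\ldots,X^{(r)}$ retain degree $O(D)$, which gives the count of
monomials. Each of the $O(D)$ steps multiplies by polynomials from one
family of height $o(w)$, with $O(\nu)$ terms and degree $O(\nu)$ in
$\zeta$. This gives the remaining bounds.
\end{proof}

\subsection{The order of the choices}
First put
\[
 A=\frac1{54C_1d},\qquad \ell=27C_1A^2=\frac A{2d}.
\]
Next fix $m$ so large that, with $\kappa$ from Lemma~\ref{lem:heights},
\begin{equation}\label{eq:m}
 \frac{Am}{2d}>2+2\kappa+\lambda_*(\sqrt{rm}+1).
\end{equation}
Then choose $m$ terms of the sequence successively, with data
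$\nu_i,w_i,v_i,G_i,g_i$. Take $w_1$ large, and take each
$w_{i+1}/\nu_{i+1}$ large compared with $w_i$. This is possible since
$w/\nu\to\infty$. Finally take a large real number $U$ and set
\[
 D_i=\lfloor U/w_i\rfloor,\qquad N_i=\nu_iD_i,\qquad
 L=K(\rho_1,\ldots,\rho_m).
\]
The successive ratios in $N_1,D_1,\ldots,N_m,D_m$ can thus be made
larger than any given constant.

From now on, $o(U)$ denotes a quantity whose ratio to $U$ is as small
as we wish, provided that $w_1$ is large enough and $U$ is large enough
in terms of the $m$ chosen terms. In particular, $N_1=o(U)$ and
$D_iw_i=U+o(U)$.

\section{An auxiliary polynomial of small height}\label{sec:auxiliary}
Call an array $\alpha=(\alpha_{ij})$ with $0\leq\alpha_{ij}\leq D_i$
\emph{balanced} if
\[
 \left|\sum_{i=1}^m\frac{\alpha_{ij}}{D_i}-\frac m2\right|\leq\sqrt{rm}
 \qquad(1\leq j\leq r).
\]
For a uniformly random array, each sum has mean $m/2$ and variance at
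most $m/4$. By Chebyshev's inequality, at least three quarters of the
arrays are balanced. We seek $P$ as a linear combination of monomials
\[
 \prod_i\zeta_i^{j_i}\,{y_i'}^{\beta_i}X_i^{\alpha_i},\qquad
 0\leq j_i\leq\ell N_i,\quad \beta_i\in\{0,\ldots,D_i\}^{s_0},\quad
 \alpha\text{ balanced}.
\]
There are at least $\frac34\ell^m\prod_iN_iD_i^{s_0+r}$ unknown
coefficients.

Applying Lemma~\ref{lem:division} in each block gives, on
$(\mathcal W\times\C^r)^m$,
\begin{equation}\label{eq:identity}
 P\prod_iq(z_i,y'_i)^{C_0D_i}g_i^{D_i}
 =\sum_{j,l}W_{j,l}(y,X)\prod_i\zeta_i^{j_i}G_i^{l_i}.
\end{equation}
The coefficients of the $W_{j,l}$ are linear in the unknowns. We impose
\begin{equation}\label{eq:conditions}
 W_{j,l}=0\quad\text{whenever}\quad
 \sum_i\left(\frac{j_i}{N_i}+\frac{l_i}{D_i}\right)<Am.
\end{equation}
For large $U$, the unit cubes based at these pairs $(j,l)$ lie in the
simplex with $Am$ replaced by $2Am$. The number of pairs is thus at most
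\[
 \frac{(2Am)^{2m}}{(2m)!}\prod_iN_iD_i\leq(9A^2)^m\prod_iN_iD_i.
\]
Hence \eqref{eq:conditions} consists of at most
$(\ell/3)^m\prod_iN_iD_i^{s_0+r}$ equations. This is less than half the
number of unknowns. The matrix of the system has entries in $L$ and
height $o(U)$.

Under this dimension condition, the Siegel lemma of Bombieri and Vaaler
\cite{bv} gives a nonzero solution over $L$. Its projective height is at
most the height of the matrix, plus the logarithm of the number of
unknowns, plus a constant depending on $L$. The field $L$ was fixed
before $U$. Normalizing one coefficient to be $1$, we obtain $P\ne0$
with
\begin{equation}\label{eq:P-height}
 h^*(P)=o(U).
\end{equation}

\section{Arithmetic and analytic bounds}\label{sec:bounds}
We claim that $\iota(P,x_0)\geq1$ at $x_0=(1,y^0,v_i)_i$. Suppose not.
Choose $\gamma$ of least weight with
\[
 \theta=P_\gamma(x_0)\ne0.
\]
Then $\theta\in L$ and $\wt\gamma<1$. We bound $\theta$ at every place.

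\subsection{The places away from $\fp_0$}
By \eqref{eq:derivative-height} and \eqref{eq:P-height}, $P_\gamma$ has
height $o(U)$ in the coordinates $\zeta$. It has $e^{o(U)}$ terms, and
substituting $y_i=y^0$ costs $O(D_1)=o(U)$.

By Lemma~\ref{lem:heights}, its exponents in $\zeta_i$ lie between
$-\kappa\gamma^t_i$ and $\ell N_i+\kappa\gamma^t_i$. The total
contribution of $\zeta_i=1/\rho_i$, over any set of places, is
therefore at most
\[
 \sum_i(\ell N_i+2\kappa\gamma^t_i)h(\rho_i)\leq(\ell m+2\kappa)U.
\]
Its exponents in $X$ are $\alpha-\gamma^\chi$ with $\alpha$ balanced.
The corresponding monomials are units outside $S$. At $\fp\in S$ they
satisfy
\[
 \log\Bigl|\prod_iv_i^{\alpha_i-\gamma^\chi_i}\Bigr|_\fp
 \leq\frac{mU}2\sum_j\lambda_{j\fp}
 +(\sqrt{rm}+1)U\sum_j|\lambda_{j\fp}|+o(U).
\]
The first terms cancel when summed over $\fp\ne\fp_0$, by
\eqref{eq:balance}. Consequently
\begin{equation}\label{eq:arithmetic}
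 \sum_{\fq\nmid\fp_0}d_\fq\log|\theta|_\fq
 \leq\bigl(\ell m+2\kappa+\lambda_*(\sqrt{rm}+1)\bigr)U+o(U).
\end{equation}

\subsection{The places above $\fp_0$}
A place $\fq\mid\fp_0$ is induced by an embedding $L\to\C$ that is the
identity on $K$. This embedding preserves each $|\rho_i|$. It also fixes
$G_i$ and $g_i$, regarded as polynomials in $(z_i,y_i,X_i)$. Thus
\eqref{eq:local-sizes} and \eqref{eq:identity} hold in this embedding.

Since $\gamma$ has least weight, $\theta$ is also the coefficient of
$(t,\eta,\chi)^\gamma$ in the untruncated expansion
\[
 P\bigl((1+t_i,\ y(1+t_i)+\eta_i,\ v_i+\chi_i)_i\bigr).
\]
This function is holomorphic for $|t_i|<1$ and involves only the
entries $\eta'_i$ of $\eta_i$. Consider the torus on which $|t_i|=r_0$
and all entries of $\eta'_i,\chi_i$ have modulus $e^{-w_i}$. Each of its
points lifts to $(\mathcal W\times\C^r)^m$ by \eqref{eq:lift}, without
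changing the value of $P$.

At the lifted point, the factor multiplying $P$ in \eqref{eq:identity}
has modulus at least $e^{-o(U)}$. The right side has $e^{o(U)}$ terms,
and $|W_{j,l}|\leq e^{o(U)}$. In every nonzero term we have
$j_i=O(N_i)$ and $l_i\leq D_i$. Hence \eqref{eq:local-sizes} and
\eqref{eq:conditions} give
\[
 \log\Bigl|\prod_i\zeta_i^{j_i}G_i^{l_i}\Bigr|
 \leq-\sum_i\left(\frac{j_i}{N_i}+\frac{l_i}{D_i}\right)D_iw_i+o(U)
 \leq-AmU+o(U).
\]
So $|P|\leq e^{-AmU+o(U)}$ on the torus. As $\wt\gamma<1$, Cauchy's
estimate costs a factor at most $r_0^{-N_1}e^U$. We obtain
\begin{equation}\label{eq:analytic}
 \log|\theta|_\fq\leq(1-Am)U+o(U)\qquad(\fq\mid\fp_0).
\end{equation}

The weights $d_\fq$ of these places have sum between $1/d$ and $1$. The
product formula, with \eqref{eq:arithmetic} and \eqref{eq:analytic},
now gives
\[
 0\leq\left(1-\frac{Am}{2d}+2\kappa+\lambda_*(\sqrt{rm}+1)\right)U+o(U).
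\]
By \eqref{eq:m}, the right side is at most $-U+o(U)$. This is
impossible, and the claim follows.

\section{The contradiction}\label{sec:contradiction}
We have $\iota(P,x_0)\geq1$ and $h^*(P)+N_1=o(U)$, while
$D_iw_i=U+o(U)$. Theorem~\ref{thm:propagation} applies. Put
$\sigma=1/(J+1)$. Every derivative of $P$ in the variables $X$ of weight
less than $\sigma$ vanishes at $(z_i,y(z_i),v_i)_i$, for all
$z_1,\ldots,z_m$ near $1$.

The polynomial $P$ involves only the entries $y'_i$ of $y_i$. The
functions $z_i,y'(z_i)$, for $1\leq i\leq m$, are algebraically
independent over $\C$. Expand $P$ in monomials in $(\zeta,y')$, and let
$Q(X)$ be a nonzero coefficient. It follows that $Q$ has index at least
$\sigma$ at $(v_1,\ldots,v_m)$, with weight $1/D_i$ on block $i$.
Moreover $h(Q)\leq h^*(P)=o(U)$.

By Lemma~\ref{lem:product}, some $v_i$ is a zero of a nonzero polynomial
$R$ with
\[
 \deg R\leq C,\qquad h(R)\leq C\,\frac{h(Q)+D_1}{D_i},
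\]
where $C$ depends only on $m,r,\sigma$. The ratio $h(R)/w_i$ is
arbitrarily small if $w_1$ and then $U$ are large enough. This
contradicts Lemma~\ref{lem:generic} and proves
Theorem~\ref{thm:main}.\qed

\part{Consequences}\label{part:consequences}
\section{Prime factors and recurrence sequences}\label{sec:consequences}
\begin{corollary}[Approximation by $S$-units]
Let $\xi\in\Eb^*$, let $\Gamma\subset\Qb^*$ be finitely generated, and
let $\varepsilon>0$. There is $c>0$ such that
$|\xi-u|\geq cH(u)^{-\varepsilon}$ for all $u\in\Gamma\setminus\{\xi\}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the two terms $\xi$ and $-u$.
\end{proof}

\begin{corollary}[Prime factors of approximations]
Let $\xi\in\Eb$ be real and irrational. Fix a finite set of primes, and
let $x^*$ be the largest divisor of $|x|$ coprime to them. There is
$\delta>0$ such that $p^*q^*\geq q^\delta$ for all integers $p,q$ with
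$|q\xi-p|\leq1$ and $q$ sufficiently large. In particular, for every
integer $b\geq2$, the greatest prime factor of
$\lfloor\xi b^k\rfloor$ tends to infinity with $k$. So does that of
$p_kq_k$, where $p_k/q_k$ are the convergents of $\xi$.
\end{corollary}
\begin{proof}
Put $B=\max(p^*,q^*)$ and $u=(q/q^*,\,p/p^*)$. Then
$H(u)=\max_k|u_k|\geq q/B$. Theorem~\ref{thm:main} with
$\varepsilon=1/2$ and $a=(q^*,-p^*)$ gives
$1\geq(2B)^{-C}(q/B)^{1/2}$. This proves the first assertion. The others
follow because the finite set of primes is arbitrary.
\end{proof}

\begin{corollary}[Growth of recurrence sequences]
Let $x_k=\sum_jp_j(k)\alpha_j^k$ be a finite nonempty sum, with nonzero
$p_j\in\Eb[T]$ and $\alpha_j\in\Qb^*$. If no quotient
$\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity, then
$|x_k|^{1/k}\to\max_j|\alpha_j|$.
\end{corollary}
\begin{proof}
Expand $x_k$ in terms $\xi k^l\alpha_j^k$ with $\xi\ne0$. By the
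Skolem--Mahler--Lech theorem, each nonempty subsum vanishes for only
finitely many $k$. Apply Theorem~\ref{thm:main}, with $h(a)=O(\log k)$
and $h(u)=O(k)$, and let $\varepsilon\to0$.
\end{proof}

For example, let $f$ be an $E$-function and let $Q\in\Qb[z]$ satisfy
$Q(0)\ne0$. Suppose that $f/Q$ has a pole, and that no quotient of two
distinct poles is a root of unity. Its principal parts have
coefficients in $\EE$, and the remainder is entire. Hence the upper
limit in the Cauchy--Hadamard formula for $f/Q$ at $0$ is a true limit.

\section{Scope and effectivity}\label{sec:scope}
The argument needs $m$ exceptional sums of widely separated heights, so
it gives no value for $C$ in Theorem~\ref{thm:main}. No upper bound on
the separation is required. For algebraic coefficients, Evertse's
theorem gives an exponent of $H(a)$ that is independent of
$\varepsilon$ and $\Gamma$. We do not obtain this uniformity.

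The restriction to $S$-units enters the estimates through
\eqref{eq:balance}. Each Pad\'e variable has an arithmetic cost $\ell$
of order $A^2$, while the gain has order $A$. Thus $A$ must be small.
A small gain suffices here because balanced monomials in $S$-units cost
only $O(\sqrt m)$. For unrestricted rational numbers the cost has order
$m$, and this construction does not reach the exponent $2$.

\appendix
\part*{Appendix}
\section{A form of the product theorem}\label{app:product}
The following statement is a special case of Faltings' arithmetic
product theorem \cite{faltings}. We derive it from
Lemma~\ref{lem:component} in the form needed above.

\begin{lemma}\label{lem:product}
Given $m,r\geq1$ and $\sigma>0$, there is $C$ with the following
property. Suppose that $D_i>CD_{i+1}$ for $1\leq i<m$. Let
$Q\in\Qb[X_1,\ldots,X_m]$ be nonzero, of degree at most $D_i$ in each of
the $r$ variables of $X_i$. Give these variables weight $1/D_i$. If $Q$
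has index at least $\sigma$ at $(v_1,\ldots,v_m)\in(\Qb^*)^{rm}$, then
some $v_i$ is a zero of a nonzero polynomial $R$ with $\deg R\leq C$ and
$h(R)\leq C(h(Q)+D_1)/D_i$.
\end{lemma}
\begin{proof}
Use the chain of components from the proof of
Theorem~\ref{thm:propagation}, with step $\sigma/(rm+1)$ and the divided
derivatives of $Q$. It gives a proper subvariety $Z$ through
$(v_1,\ldots,v_m)$ to which Lemma~\ref{lem:component} applies, with
$\omega=X$ and $\mathfrak h\leq h(Q)+O(D_1)$. The products $d_\cA$ of
any two normal bases have bounded ratio. For $C$ large, a vector in a
normal basis can therefore be exchanged only for one in the same block.

Choose a block $i$ that meets some normal basis. By the exchange
property it meets all of them. The coordinates of block $i$ are thus
algebraically dependent on $Z$. Take a minimal dependent subset, and
let $R$ be its irreducible relation. Then $R(v_i)=0$.

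Omit any one variable from this subset, and extend the rest to a
transcendence basis of coordinates. Let $\cA$ be the complementary
normal basis. Apply \eqref{eq:component} with $\cB=\cA$ to a general
fibre. The first inequality bounds the degree of the projection, and
hence the degree of $R$ in the omitted variable. So $\deg R=O(1)$.

The second inequality gives a Zariski dense set of points of $Z$ whose
coordinates in block $i$ have height $O(\mathfrak h/D_i)$. Their
projections are dense in the hypersurface $R=0$. Up to a scalar, $R$ is
the only nonzero polynomial in its variables, of degree at most
$\deg R$, that vanishes at these points. A bounded number of them
already determine it, and Cramer's rule gives the height bound.
\end{proof}

\end{document}
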